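\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\def\mb{\overline{\mathcal M}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\cO{{\mathcal O}}
\def\cC{{\mathcal C}}
\def\cV{{\mathcal V}}
\def\cR{{\mathcal R}}
\def\cK{{\mathcal K}}
\def\fp{{\mathfrak p}}
\def\fq{{\mathfrak q}}
\def\ff{{\mathfrak f}}
\def\ess{\operatorname{ess}}
\def\Spec{\operatorname{Spec}}
\def\Sym{\operatorname{Sym}}

\begin{document}
\title[Estimates of Weil-Petersson and Faltings heights]{Estimates of Weil-Petersson and Faltings heights \\ via effective arithmetic divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and Statement of Results}
The Weil-Petersson form represents a multiple of the ample class $\kappa_1=12\lambda-\delta$ on $\mb_g$ \cite{wo}, so the volume of the moduli space is tied to its effective divisors. Schumacher and Trapani \cite{st} used this to extend estimates of Penner \cite{pe} and Grushevsky \cite{gr} to closed surfaces. For $V_g=\int_{\mb_g}\kappa_1^{3g-3}$ and large $g$ they obtained
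\begin{equation}\label{vol}
c^g(2g)!\le \frac{V_g}{(3g-3)!}\le C^g(2g)! .
\end{equation}
Precise asymptotics followed \cite{mi,mz,lx}. Recently Bakker and Grushevsky \cite{bg} passed in the other direction, from volumes to divisors, and showed that the infimum of the slopes of effective divisors has order $(\log g)^{-2}$.

The moduli space is defined over $\Z$. There the slope problem has a counterpart, in which the fibre at the infinite place takes the role of the boundary. It asks how small an integral modular form on $\mb_g$ can be or, equivalently, how small the height of a general curve can be.

Let $X$ be a smooth curve of genus $g\ge2$ over a number field $K$, with a stable model $\mathcal X$ over $\cO_K$. We metrize $\lambda$ by the determinant of the product $\frac{i}{2\pi}\int\eta\wedge\bar\eta'$ on holomorphic forms, which is Deligne's normalization. We give the relative dualizing sheaf $\omega$ the hyperbolic metric. Put
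$$
h_F(X)=\frac{\widehat{\deg}\,\bar\lambda}{[K:\Q]},\qquad
h_{WP}(X)=\frac{\bar\omega^2}{[K:\Q]}.
$$
The first is the stable Faltings height. The second is the height attached to $\kappa_1$ and a metric whose curvature is a multiple of the Weil-Petersson form. The {\it essential minimum} $\ess_F(g)$ is the infimum of all $T$ such that the curves with $h_F\le T$ are Zariski dense in moduli, and $\ess_{WP}(g)$ is defined likewise.

In genus one the essential minimum is $-0.7486\ldots$; see \cite{bmr,bmqs}. In large genus there is Bost's bound $h_F\ge-\frac g2\log2\pi$ \cite{bo}, and there are upper bounds in terms of the Belyi degree \cite{ja}. Heights have been computed or estimated for special curves, such as $X_0(N)$ \cite{jk} and $y^2=x^n-1$ \cite{wl}. For the general curve, however, we know of no earlier result giving the order of growth, and of no superlinear lower bound.

Here we determine this order. A {\it form of weight $k$} will mean a section of $\lambda^k$, $k\ge 1$, on the stack $\mb_g$ over $\Z$.

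\begin{theorem}\label{thm1}
Let $g\ge2$. Every nonzero form $f$ of weight $k$ satisfies $\sup\|f\|\ge (g!)^{-k/2}$, and
$$
\ess_F(g)\le\tfrac12\log g! .
$$
\end{theorem}

\begin{theorem}\label{thm2}
There is an absolute constant $c>0$ such that for all large $g$
$$
\ess_{WP}(g)\ge c\,g\log g .
$$
\end{theorem}

Since $h_{WP}\le12h_F+Cg$, the two theorems give
\begin{equation}\label{order}
\ess_F(g)\asymp\ess_{WP}(g)\asymp g\log g\qquad(g\to\infty).
\end{equation}

Both proofs use covers of the line and their critical values, in the setting of \cite{elsv}. When some critical values merge into a fibre with multiplicities $w_1,w_2,\dots$, the product of the remaining ones acquires the factor $\prod w_i^{w_i}$. For covers of degree $d$ with a single pole this factor is offset by $d^d$, which leads to Theorem~\ref{thm1}. For covers with simple poles nothing offsets it, and it makes all but an exponentially small proportion of the integral functions on the Hurwitz space small. The lower bound in (\ref{vol}) is exactly strong enough to turn these functions into a small section on $\mb_{g,3g}$ (Theorem~\ref{thm3}). Theorem~\ref{thm2} follows by integrating over the marked points.

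\section{Proof of the height estimates}
The letters $c,C$ denote positive absolute constants, which may change from line to line. The symbols $O$ and $o$ refer to $k\to\infty$ with $g$ fixed. Results on schemes are applied to stacks by descending a power of the line bundle to the coarse space. We shall use the following facts.

\begin{itemize}
\item[(a)] An adelic line bundle on a projective variety over $\Q$ with nonnegative essential minimum is pseudo-effective. That is, its sum with any positive multiple of a big adelic line bundle is big \cite{qy}; the semipositive case is due to Balla\"y \cite{ba}.
\item[(b)] The cotangent lines $\psi_j$ on $\mb_{g,d}$ are nef and big, and they are semiample in positive characteristic \cite{ke}.
\item[(c)] A line bundle on a proper $\Z$-scheme is semiample if it is semiample over $\Q$ and over every ${\mathbb F}_p$ \cite[Theorem 1.2]{wt}.
\item[(d)] With the Arakelov metric, $\omega$ has nonnegative degree on every integral curve in $\mathcal X$ \cite[Theorem 5]{fa}. A hermitian line bundle is {\it nef} if it has this property and semipositive curvature. Products of nef bundles are nonnegative on effective cycles \cite{zh,mo}.
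\item[(e)] By the arithmetic Riemann-Roch theorem \cite{de,gs},
$$
12h_F=h_{WP}+\delta_{\rm fin}-\frac6{[K:\Q]}\sum_{K\to\C}\log\frac{\det'\Delta}{\rm Area}+a(g).
$$
Here $\delta_{\rm fin}\ge0$ counts nodes, $\Delta$ is the hyperbolic Laplacian, and $|a(g)|\le Cg$.
\end{itemize}

\begin{lemma}\label{comp}
We have $h_{WP}\le12h_F+Cg$. For a suitable $C\ge1$ the bundle $\bar\omega'=(\omega,\|\cdot\|_{\rm hyp}/C)$ is nef on every $\mathcal X$. In particular $h_{WP}\ge-Cg$ and $h_F\ge-Cg$.
\end{lemma}

\begin{proof}
Let $\vartheta$ be the heat trace, and let $\vartheta_0$ be the area times the diagonal heat kernel of the hyperbolic plane. Up to a term bounded by $Cg$,
$$
-\log{\det}'\Delta=\int_0^1(\vartheta-\vartheta_0)\frac{dt}t+\int_1^\infty(\vartheta-1)\frac{dt}t .
$$
Both integrands are nonnegative, so (e) gives the first claim.

By (d) it remains to show $\|\cdot\|_{\rm hyp}\le C\|\cdot\|_{\rm Ar}$ on $\omega$. Let $\iota$ be the smaller of $1$ and the injectivity radius at a point $p$. Identify the disc of radius $\iota$ about $p$ with $|\zeta|<2$. Then $\|d\zeta\|_{\rm hyp}\le C/\iota$ at $p$. Let $\mu$ be the canonical probability measure, $G$ Arakelov's Green function, and $\nu$ the uniform probability measure on $|\zeta|=1$. Jensen's formula in both variables gives
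$$
\log\|d\zeta\|_{\rm Ar}(p)=I-2\int_{|\zeta|<1}\log\frac1{|\zeta|}\,d\mu,\qquad I=-\iint\log G\,d\nu\,d\nu .
$$
The density of $\mu$ is subharmonic, so it is at most $C$ on $|\zeta|\le1$. Moreover $I$ is the energy of $\nu-\mu$, so
$$
I\ge2\pi\Big(\int\phi\,d(\nu-\mu)\Big)^2\Big/\int|\nabla\phi|^2\ge0
$$
for all nonconstant Lipschitz $\phi$. This settles the case where $\iota$ is bounded below.

For small $\iota$, the collar theorem puts $p$ on the middle circle of an embedded flat cylinder $|s|<2L$ of circumference one, with $L\ge c/\iota$. Take $\phi=\max(0,1-|s|/L)$. The measure $g\mu$ is bounded by the Bergman form of the cylinder. Against this form $\phi$ has integral $1/4$, up to a term exponentially small in $L$, whereas $\int\phi\,d\nu\ge1-C/L$. Hence $I\ge cL\ge\log(1/\iota)-C$.
\end{proof}

\begin{lemma}\label{dual}
The number $\ess_F(g)$ is the supremum of $-\frac1k\log\sup\|f\|$ over all $k$ and all nonzero forms $f$ of weight $k$.
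\end{lemma}

\begin{proof}
Where $f\ne0$ we have $h_F\ge-\frac1k\log\sup\|f\|$. Conversely let $T<\ess_F(g)$. Fix a form $f_0\ne0$ of weight $k_0$ which vanishes on the boundary. Let $u$ be the quotient of $\|\cdot\|$ by a continuous metric on $\lambda$ over $\mb_g(\C)$. It is continuous with values in $(0,\infty]$ and has logarithmic growth. Given $N$, choose $B$ with $\|f_0\|(u/B)^N\le1$.

The metric $\|\cdot\|'=\|\cdot\|/\max(1,u/B)$ is continuous, and its height is at least $h_F$. Since $\lambda$ is big, a sufficiently small multiple of this metric makes it arithmetically big. So (a) gives a form $f\ne0$ of some weight $k$ with $\sup\|f\|'\le e^{-Tk}$. Then $f^Nf_0^k$ has weight $k(N+k_0)$ and norm at most $e^{-TNk}\max(1,\sup\|f_0\|)^k$. Let $N\to\infty$.
\end{proof}

For Theorem~\ref{thm1} we take $d=2g+3$ and $b=2g+d-1$. We consider covers $x:X\to{\mathbb P}^1$ of genus $g$ with a single pole $p$, of order $d$, and with $b$ distinct finite critical values $z_1,\dots,z_b$. Every $(X,p)$ carries such a function, because $H^0(X,\cO(dp))$ separates subschemes of length four.

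Let $\Omega=\C((\varpi^{\R}))$ be the field of Hahn series, with valuation $v$. Fix $0=\beta_1<\beta_2<\dots<\beta_b$, with $\beta_2,\dots,\beta_b$ linearly independent over $\Q$. A cover over $\Omega$ is {\it adapted} if $v(z_j)=\beta_j$ for all $j$. It then degenerates to an admissible cover of a chain of $b$ lines (cf.\ \cite{hm,cjm}). By the Riemann-Hurwitz formula the stable reduction $X_0$ of $X$, marked by the pole and the zeros, has the following shape.
\begin{itemize}
\item[(i)] There are $b$ components. The $j$-th contains the $j$-th critical point and is a line with special points $0,1,\infty$. On it a multiple of $x$ reduces to $\xi_j^0=(\zeta^a(1-\zeta)^{a'})^{\pm1}$, with $a,a'\ge1$.
\item[(ii)] Each node $e$ joins a zero of some $\xi_j^0$ to a pole of some $\xi^0_{j'}$, with $j'>j$. The two have the same order $w_e$. The point $p$ lies on the first component.
\end{itemize}
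The critical value of $\xi_j^0$ in $\C^*$ is $c_j=(a^a{a'}^{a'}/(a+a')^{a+a'})^{\pm1}$. In a product of these numbers the nodes cancel. So for each $j$ there is a partition $w$ of $d$ with
\begin{equation}\label{tele}
c_1\cdots c_j=d^{-d}\prod w_i^{w_i}\le1 .
\end{equation}

The curve $X_0$ is defined over $\Z$. We use its universal deformation over $\cR=\Z[[q_e]]$, obtained by plumbing as in \cite{in}. At each special point take the coordinate $\zeta$, $1-\zeta$ or $1/\zeta$ which vanishes there. Let $P_j$ be the constant formal family with fibre ${\mathbb P}^1\setminus\{0,1,\infty\}$. At a node $e$ with coordinates $\zeta,\zeta'$, join $P_j$ and $P_{j'}$ by the formal chart $U_e$ given by $\zeta\zeta'=q_e$, with $1-\zeta$ and $1-\zeta'$ inverted. Then fill in the marked points.

\begin{lemma}\label{plumb}
There are units $u_e$ of $\cR$, units $\xi_j$ on $P_j$ lifting $\xi_j^0$, and units $\eta_e$ on $U_e$ such that
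$$
\xi_j=\zeta^{w_e}\eta_e\ \text{ on }P_j,\qquad u_e\xi_{j'}={\zeta'}^{-w_e}\eta_e\ \text{ on }P_{j'},
$$
and such that $\xi_j/\xi_j^0$ extends as a unit over the marked points.
\end{lemma}

\begin{proof}
For given $u_e$, the conditions say that $(\xi_j)$ trivializes a certain line bundle. Modulo the ideal $J$ generated by the $q_e$, the functions $\xi_j^0$ do so for suitable $u_e=\pm1$. The obstruction to lifting a trivialization from $\cR/J^m$ to $\cR/J^{m+1}$ lies in $H^1(X_0,\cO)\otimes J^m/J^{m+1}$. Multiplying $u_e$ by $1+\gamma_e$, with $\gamma_e\in J^m$, changes it, up to sign, by the image of $(\gamma_e)$ under $\bigoplus_e\Z\to H^1(X_0,\cO)$. This map is onto, since the components are rational. So every obstruction can be removed.
\end{proof}

Let $y_j\in\Omega$ have valuation $\beta_j$, and let $q=(q_e)$, with $v(q_e)>0$, solve
\begin{equation}\label{glue}
Q_e:=u_e(q)\,q_e^{w_e}=y_{j'}/y_j\qquad\text{for all }e.
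\end{equation}
Then the $y_j\xi_j$ glue to a function $x$ on the fibre over $q$. By Hensel's lemma it has critical values $z_j$ with the same leading terms as $c_jy_j$. So it is an adapted cover.

Every adapted cover with reduction $X_0$ arises in this way. Indeed its curve is the fibre over some $q$. The forms $d\log(x/\xi_j)$ glue to a holomorphic form with residue zero on the annulus of each node. If this form were nonzero, a multiple would reduce to a nonzero section of $\omega_{X_0}$ without residues, and there is none. Thus each $x/\xi_j$ is constant.

\medskip
{\it Proof of Theorem~\ref{thm1}.}
By Lemma~\ref{dual} only the first claim needs proof. We may replace $f$ by a power, so let $d$ divide $k$ and put $l=kg(g+1)/2d$. The Wronskian is a map $\lambda\to\psi^{g(g+1)/2}$ defined over $\Z$. It turns $f$ into a nonzero section of $\psi^{dl}$. Given a cover, write this section at $p$ as $F\,(du)^{dl}$, where $u=x^{-1/d}$. Then $F$ is a nonzero regular function on the space of covers, homogeneous of degree $l$ in $x$.

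If all $|z_j|\le1$, then $u$ identifies $\{|x|>1\}$ with the unit disc. A holomorphic form $\sum_{m\ge1}a_mu^{m-1}du$ on $X$ therefore has squared norm at least $\sum|a_m|^2/m$. By Hadamard's inequality,
\begin{equation}\label{wr}
|F|\le(g!)^{k/2}\|f(X)\|\le B:=(g!)^{k/2}\sup\|f\| .
\end{equation}
We may assume that $B$ is finite, and must show $B\ge1$.

Let $N$ be the number of covers with given critical values $z$. Let $H_i(z)$ be the $i$-th elementary symmetric function of the $N$ values of $F$. By (\ref{wr}), $H_i$ is a symmetric homogeneous polynomial of degree $il$, and its coefficients have modulus at most $(NB)^i$.

Among all monomials $z^{i\nu}$ occurring in the $H_i$, choose $\nu$ so that $m=\sum\nu_j\beta_j$ is minimal. This $\nu$ is unique. By symmetry $\nu_1\ge\dots\ge\nu_b\ge0$, and so (\ref{tele}) gives $\prod c_j^{\nu_j}\le1$. The Newton polygon shows that $v(F)\ge m$ for all adapted covers, with equality for at least one. Let $F_m$ be the coefficient of $\varpi^m$ in $F$, and let $z_j^0$ be the leading coefficient of $z_j$. The usual bound for the roots of a polynomial gives
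\begin{equation}\label{lead}
|F_m|\le2NB\prod|z_j^0|^{\nu_j}.
\end{equation}

Take an adapted cover with $v(F)=m$, scaled so that $y_1=1$, and let $X_0$ be its reduction. The leading coefficient of $\xi_1$ at $p$ is a unit of $\cR$. Hence there is $\Phi\in\cR$ with $F=\Phi(q)$ for all solutions of (\ref{glue}) with $y_1=1$.

The ring $\cR$ is finite and free over $\Z[[Q_e]]$. Substitute (\ref{glue}) in the characteristic polynomial of $\Phi$. We obtain a monic polynomial over $\Z[[y_2/y_1,\dots,y_b/y_{b-1}]]$ whose roots are the values of $F$ at the solutions. The valuations of its coefficients depend only on the $\beta_j$, by their independence. So the least valuation of a root is still $m$ if we take $y_j=\varpi^{\beta_j}$. For this choice the numbers $F_m$ are the roots of a monic polynomial over $\Z$, and they are not all zero. One of them has modulus at least one. Since now $z_j^0=c_j$, (\ref{lead}) yields $1\le2NB$. Applying this to all powers of $f$ we get $B\ge1$.
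\qed

\medskip
We turn to the lower bound. From now on $g$ is large and
$$
d=3g,\quad r=2g+1,\quad n=6g-3,\quad b=2g+2d-2=n+r .
$$
Consider the cone over $\mb_{g,d}$ of triples $(X,p,x)$, where $x\in H^0(X,\cO(D))$ and $D=p_1+\dots+p_d$. Over ${\mathcal M}_{g,d}$ it is a vector bundle $\cV$ of rank $r$. Let $\cC$ be the normalization of the closure of $\cV$ over $\Z$. Let $A=\bigoplus A_k$ be its ring of global functions, graded by scaling $x$. The polar part of $x$ at $p_j$ is a linear function $a_j$ with values in $\psi_j^{-1}$.

Over $\Q$, the covers of degree $d$ with $b$ distinct finite critical values form a dense open subset of $\cV$. We call them {\it simple}. Let $s_1,\dots,s_b$ be the elementary symmetric functions of the critical values.

\begin{lemma}\label{weil}
Let $(\mathcal X,p,x)$ be a point of $\cC$ over the valuation ring of a complete, algebraically closed, non-archimedean field of characteristic zero. Let $Y$ be the normalization of a component of the generic fibre on which $x$ is not constant. Let $w_i$ be the orders of the zeros of $x$ on $Y$, and let $z_j$ be its critical values other than $0,\infty$, counted with multiplicity. Then $|z_j|\le1$ and
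$$
\prod|z_j|\le\prod|w_i|^{w_i}.
$$
\end{lemma}

\begin{proof}
Outside the residue discs of the marked points we have $|x|\le1$. On such a disc $x=a/\zeta+h(\zeta)$, with $a$ and $h$ integral, and at a critical point $x=h+\zeta h'$. This proves the first claim. It also shows that $\{|x|>1\}$ is a disjoint union of open discs $|\zeta|<|a|$, each containing one pole and no zero.

Mark $Y$ by the zeros and poles of $x$. If the result is unstable, then $x$ has degree one and there is nothing to prove. Otherwise take its stable model, with logarithmic dualizing sheaf $\omega_{\log}$. For each component $Z$ of the special fibre, $|x|$ has a constant value $|x|_Z$ on the points reducing to nonspecial points of $Z$. A vertex of the stable skeleton cannot lie in an open disc with only one marked point \cite{bpr}. Hence $|x|_Z\le1$.

Choose a rational section $\eta$ of $\omega_{\log}$ which generates it at the nodes and marked points of the special fibre. Let $E$ be its divisor on $Y$. Then
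$$
|x(E)|=\prod_Z|x|_Z^{\deg\omega_{\log}|_Z}\le1 .
$$
The function $\phi=dx/(x\eta)$ takes unit values at the poles of $x$. At the $i$-th zero its value is $w_i$ times a unit. Weil reciprocity gives $\prod z_j=x(E)\,\phi(\operatorname{div}x)$.
\end{proof}

Applied at the prime divisors of $\cC$, the lemma shows that $s_j\in A_j$. So every point of $\cC$ has a {\it critical polynomial} $T^b-s_1T^{b-1}+\cdots$. For a constant function $x=a$ it is $(T-a)^b$, by homogeneity and translation. At a complex point let $\rho(x)$ be the largest modulus of its roots.

A complex point $(X,p,x)$ of $\cC$ is a limit of simple covers $(X_i,x_i)$. Let $Y$ be the normalization of the union of the components on which $x$ is not constant. Outside a finite set of values, the covers $x_i$ converge to $x|_Y$ together with one trivial sheet for each $p_j$ that is not a pole of $x$. So along a small circle about any value, $x_i$ and $x|_Y$ have the same monodromy, up to fixed points. In particular the finite critical values of $x|_Y$, with multiplicity, are among the roots of the critical polynomial.

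\begin{lemma}\label{fg}
The ring $A$ is finitely generated, $A_\Q$ is finite over $\Q[s_1,\dots,s_b]$, and $\cC\to\Spec A$ is proper and surjective.
\end{lemma}

\begin{proof}
Suppose that all $s_j$ vanish at a complex point. Then each component of $Y$ is mapped isomorphically to ${\mathbb P}^1$. By stability such a component has a special point at which $x\ne0,\infty$. A small loop around this point is homotopically nontrivial in $X_i\setminus D$. But it lies over a disc in $\C$ on which $x_i$ is a trivial cover, a contradiction. So $Y$ is empty, $x$ is constant, and $x=0$. Thus the $s_j$ have no common zero on the projectivization of $\cC_\Q$.

Now take a point with $x\ne0$ in positive characteristic. If some $a_j\ne0$, then by (b) there is a section of some $\psi_j^m$, in that characteristic, whose product with $a_j^m$ does not vanish there. Otherwise $x$ is constant and $s_b\ne0$. By (c), $\cO(1)$ is semiample on the projectivization of $\cC$. So finitely many homogeneous elements of $A$ define a proper map from $\cC$ to an affine space, and over $\Q$ the $s_j$ do so. The claims follow.
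\end{proof}

We say that a prime $\fp$ of $A$ has {\it level $j$} if $\fp\cap\Z=0$ and $\fp_\Q$ lies over $(s_{j+1},\dots,s_b)$. Such primes are graded. Take a complex point of $V(\fp)$ with $s_j\ne0$. The nearby simple covers have $b-j$ critical values near zero. Let $w$ be the cycle type of their monodromy along a small circle enclosing these values. It is well defined and locally constant on $V(\fp)\setminus\{s_j=0\}$, because $\Spec A_\C$ is normal. Its parts larger than one are the multiple zeros of $x|_Y$ at any point of $\cC$ lying above. So it is also invariant under conjugation, and depends only on $\fp$. Put
$$
\Gamma(\fp)=\prod w_i^{w_i}.
$$

By Lemma~\ref{fg}, every discrete valuation ring between $A/\fp$ and its quotient field gives, after extension, a point of $\cC$ as in Lemma~\ref{weil}. There $s_j$ is the product of the nonzero roots of the critical polynomial, all of which are integral. Hence $|s_j|\le|\Gamma(\fp)|$, and we conclude that
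\begin{equation}\label{divis}
s_j/\Gamma(\fp)\ \text{ is integral over }A/\fp .
\end{equation}
One may view this as an arithmetic refinement of the boundary expression for $\psi$-classes on double ramification cycles in \cite{bssz}.

A {\it flag} is a chain $\fp_j\subset\dots\subset\fp_0$ of primes of the indicated levels. It is {\it complete} if $j=b$. We always repeat a flag according to its multiplicity, which is the product over $i$ of the orders of $s_i|_{V(\fp_i)}$ along $V(\fp_{i-1})$. Fix $0<\varepsilon<1/8$, and let $g$ be large in terms of $\varepsilon$. An index $i\ge 1$ of a flag is {\it good} if $\log\Gamma(\fp_i)\ge\varepsilon d\log d$.

\begin{lemma}\label{count}
There are at most $C^gd^{2b-d}$ complete flags. At most $C^g\varepsilon^{g/2}d^{2b-d}$ of them have fewer than $g/2$ good indices.
\end{lemma}

\begin{proof}
Choose algebraically independent values $s_1,\dots,s_b$, each sufficiently small in terms of the preceding ones. Then $|z_1|\gg\dots\gg|z_b|$. Letting $s_b,s_{b-1},\dots$ tend to zero in turn assigns a flag to each cover over this point. By conservation of number, each flag occurs with its multiplicity. So the complete flags correspond to the transitive tuples $(\tau_1,\dots,\tau_b)$ of transpositions in $S_d$ with product one. The cycle type attached to $\fp_j$ is that of $\sigma_j=\tau_1\cdots\tau_j$.

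Call $j$ a {\it cut} if $\sigma_j$ has more cycles than $\sigma_{j-1}$. There are $b/2=d-1+g$ cuts. Call $j$ {\it separating} if $\tau_j$ joins two orbits of $\langle\tau_{j+1},\dots,\tau_b\rangle$. There are $d-1$ separating indices. They are cuts, since each cycle of $\sigma_j$ lies in one such orbit.

At a separating index let $l_j$ be the length of the shorter new cycle. It is at most the size of the smaller of the two orbits. When $m$ singletons are merged successively into one set, the product of the smaller sizes is at most $2^{m-1}/m$, by induction on $m$. Hence $\prod l_j\le2^d$. This leaves at most $4^d(\sum_{l\ge1}l^{-2})^d$ sequences $(l_j)$.

Fix the cuts, the separating indices and the $l_j$, in at most $C^g$ ways. Now choose the $\tau_j$ in order. At a separating index $\tau_j=(i,\sigma_{j-1}^{l_j}(i))$ for some $i$, which leaves $d$ choices. At any other index there are at most $d^2$. This gives the first bound.

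If $j-1$ is not good, then the cycles of $\sigma_{j-1}$ longer than $\sqrt d$ contain at most $2\varepsilon d$ points. So there are at most $4\varepsilon^2d^2+d^{3/2}\le\varepsilon d^2$ choices for a cut at $j$. With fewer than $g/2$ good indices, this applies to at least $g/2$ of the $g$ nonseparating cuts. Their positions can be fixed in $2^g$ ways.
\end{proof}

We give $\R[s_1,\dots,s_b]$ the $L^2$ norm of the torus $|z_1|=\dots=|z_b|=1$. If $B$ is a finitely generated graded $A$-module, we choose homogeneous generators of $B_\R$ over this ring and give each $B_k\otimes\R$ the quotient norm. Graded homomorphisms are then bounded uniformly in $k$. In particular the choice of generators matters only up to a bounded factor. If $s_{j+1},\dots,s_b$ annihilate $B$, then $s_j^m$ acts as the $j$-th elementary symmetric function of $z_1^m,\dots,z_b^m$. So its operator norm satisfies
\begin{equation}\label{op}
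\|s_j^m\|\le2^b\qquad\text{for all }m .
\end{equation}
The {\it reduced length} of a vector in an ordered basis is its distance from the span of its predecessors.

\begin{lemma}\label{basis}
Let $\fp$ have level $j$. Then $(A/\fp)_k$ contains an ordered basis of $(A/\fp)_k\otimes\Q$ with the following properties. All reduced lengths are at most $e^{O(k)}$. All but $o(k^{j-1})$ of the vectors are labelled by distinct pairs $(\ff,m)$. Here $\ff$ is a flag starting at $\fp$, and $m\in\Z_{\ge0}^j$ satisfies $\sum im_i=k-k_\ff$, with $k_\ff$ independent of $k$. The vector labelled $(\ff,m)$ has reduced length
$$
O\Big(\prod_i\Gamma(\fp_i)^{-m_i}\Big).
$$
\end{lemma}

\begin{proof}
We use induction on $j$. For $j=0$ we have $A/\fp=\Z$. For $j>0$ let $\theta=s_j/\Gamma(\fp)$ and $B=(A/\fp)[\theta]$. By (\ref{divis}) this is a finite $A$-module. A fixed positive integer multiplies it into $A/\fp$, so it suffices to find the basis in $B$.

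Filter $B/\theta B$ so that the quotients are shifts of modules $A/\fq$, with $\fq$ a graded prime. Discard those that are $\Z$-torsion. Each $\fq$ of level $j-1$ occurs as often as the order of $s_j$ along it, and there we use the induction hypothesis. The remaining quotients have rank $o(k^{j-2})$ in degree $k$. They are spanned by monomials in generators of $A$, which have norm at most $e^{O(k)}$. Concatenating lifts of these bases, we get bases of the graded pieces of $B/\theta B$.

Now take the vectors $\theta^{m_j}y$, where $y$ lifts a basis vector of degree $k-jm_j$, and order them by decreasing $m_j$. By (\ref{op}) the reduced length of $\theta^{m_j}y$ is at most a fixed multiple of $\Gamma(\fp)^{-m_j}$ times that of the class of $y$.
\end{proof}

Put $t=\frac13\varepsilon^2\log d$. We call $F\in A_k$ {\it small} if $|F|\le e^{-tk/3}\rho^k$ on $\cC(\C)$. Let $E_k\subset A_k\otimes\Q$ be the span of the small elements.

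\begin{lemma}\label{small}
For large $k$, the codimension of $E_k$ is at most $C^g\varepsilon^{g/2}g^{-3g}k^{b-1}$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{basis} to $\fp=0$. Let $N_k$ be the number of labels with $\sum m_i\log\Gamma(\fp_i)\le tk$. For a given flag there are asymptotically $k^{b-1}/(b!\,(b-1)!)$ vectors $m$, and the points $(im_i/k)_i$ become equidistributed in the standard simplex.

Since $b\le3d$, the inequality above forces the sum of the $im_i/k$ over the good indices to be at most $\varepsilon$. The coordinates of a random point of the simplex are distributed like the gaps between $b-1$ random points of $[0,1]$. So with at least $g/2$ good indices this event has probability at most $2^b\varepsilon^{g/2}$. Lemma~\ref{count} now gives
$$
N_k\le C^g\varepsilon^{g/2}\frac{d^{2b-d}}{b!\,(b-1)!}\,k^{b-1}\le C^g\varepsilon^{g/2}g^{-3g}k^{b-1}.
$$

The supremum of $|F|$ on $\{\rho\le1\}$ is at most $O(k^b)$ times the norm of $F$. So for large $k$ the elements of norm at most $e^{-tk/2}$ are small. Let $L$ be the quotient of $A_k$ by the saturated sublattice they span, and let $l$ be its rank. Minkowski's second theorem, applied to $A_k$ and to this sublattice, gives
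$$
\log\operatorname{covol}L\ge-\tfrac12ltk-o(k^b).
$$
On the other hand, consider the $l$ basis vectors whose images in $L$ are independent of the images of their predecessors. The covolume of $L$ is at most the product of their reduced lengths. Hence
$$
\log\operatorname{covol}L\le-(l-N_k)tk+o(k^b).
$$
Thus $l\le2N_k+o(k^{b-1})$.
\end{proof}

We compare this with a lower bound, which comes from (\ref{vol}) by a push-pull argument of the kind used in \cite{st}.

\begin{lemma}\label{psi}
For $\Psi=\psi_1+\dots+\psi_g$ we have $\int_{\mb_{g,3g}}e^\Psi\ge c^gg^{5g}$.
\end{lemma}

\begin{proof}
On $\mb_{g,g}$ let $\kappa$ be the pull-back of $\kappa_1$ from $\mb_g$. Let $\omega_j$ be the pull-back of $\psi$ under the $j$-th map to $\mb_{g,1}$. The classes $\psi_j-\omega_j$ and $12\lambda-\kappa$ are effective. So is $\Psi-\lambda$, by evaluating the holomorphic forms at the $g$ points (cf.\ \cite{lo}). Hence $13\Psi-\kappa-\sum\omega_j$ is effective. Comparing volumes of nef classes, we find
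$$
13^{4g-3}\int_{\mb_{g,g}}e^\Psi\ge\int_{\mb_{g,g}}e^{\kappa+\sum\omega_j}\ge(2g-2)^g\frac{V_g}{(3g-3)!}\ge c^gg^{3g}.
$$
For $g\le m<3g$ the string equation gives
$$
\int_{\mb_{g,m+1}}e^\Psi=\sum_{k_1,\dots,k_g}\Big(\sum_{i=1}^g\frac1{k_i+1}\Big)\int_{\mb_{g,m}}\prod_{i=1}^g\frac{\psi_i^{k_i}}{k_i!}\ge\frac g7\int_{\mb_{g,m}}e^\Psi,
$$
because only terms with $\sum k_i\le6g$ contribute.
\end{proof}

Put $a_0=s_1$. At the generic point of ${\mathcal M}_{g,d}$, the functions $a_0,\dots,a_{2g}$ are linear coordinates on $\cV$. Indeed a function whose only poles are simple ones at $g$ general points is constant, and $a_0$ is nonzero on nonzero constants. Let $R=\binom{k+r-1}{r-1}$ be the number of monomials $a^\alpha$ of degree $k$ in these coordinates. Put $\psi^\alpha=\bigotimes_{j=1}^{2g}\psi_j^{\alpha_j}$.

\begin{lemma}\label{half}
Let $\varepsilon$ be a sufficiently small absolute constant. Then for large $k$ the space $E_k$ spans a subspace of dimension at least $R/2$ in the generic fibre of $\Sym^k\cV^*$.
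\end{lemma}

\begin{proof}
Otherwise this subspace has a complement spanned by a set $S$ of more than $R/2$ monomials. Then the subspace
$$
\bigoplus_{\alpha\in S}H^0(\mb_{g,d},\psi^\alpha)_\Q\,a^\alpha\subset A_k\otimes\Q
$$
meets $E_k$ only in zero.

For fixed $j$, the proportion of all $\alpha$ with $\alpha_j<k/10r$ is at most $1/10+o(1)$. By Markov's inequality, a proportion at least $4/5-o(1)$ of all $\alpha$ have at least $g$ entries $\ge k/10r$ among $\alpha_1,\dots,\alpha_{2g}$. Almost all $\alpha$ have all entries $\ge\sqrt k$. So at least $R/4$ members of $S$ have both properties. Large powers of each $\psi_j$ are effective. Hence for these $\alpha$, Lemma~\ref{psi} gives
$$
h^0(\psi^\alpha)\ge(k/11r)^nc^gg^{5g}.
$$
Since $R\ge k^{2g}/(2g)!$, the codimension of $E_k$ is at least $c^gg^{-3g}k^{b-1}$. For small $\varepsilon$ this contradicts Lemma~\ref{small}.
\end{proof}

We fix such an $\varepsilon$. The small section will be a determinant, and we need two estimates to bound it.

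Let $(X,p)$ be a smooth complex $d$-pointed curve. The covering of $X\setminus D$ belonging to a loop around $p_j$ is a punctured unit disc. Its coordinate $\zeta_j$ is a local coordinate at $p_j$, and we metrize $\psi_j$ by $\|d\zeta_j\|=1$. The discs $|\zeta_j|<e^{-2\pi}$ are embedded and disjoint. Suppose that $u$ identifies with the unit disc a neighbourhood of $p_j$ containing no other marked point, and that $u(p_j)=0$. Then the Schwarz lemma gives
\begin{equation}\label{schwarz}
|d\zeta_j/du|(p_j)\le1 .
\end{equation}
Taking $u=\rho(x)/x$ for a function $x$ with $d$ poles, we get $|a_j|\le\rho(x)$. By continuity this holds for all $x$. Clearly $|a_0|\le b\rho(x)$.

The next lemma follows the familiar route from metric entropy to small ball probabilities \cite{kl}.

\begin{lemma}\label{ball}
For a suitable point $o_1\in X\setminus D$, give $H^0(X,\cO(D))$ the norm $\|x\|^2=|x(o_1)|^2+\sum_{j=1}^d|a_j|^2$. For a suitable $C$, the compact set $\cK=\{\rho\le C\}$ has standard Gaussian measure at least $C^{-g}$.
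\end{lemma}

\begin{proof}
Let $W$ be the part of the hyperbolic surface $X\setminus D$ where the injectivity radius is at least a small absolute constant $\iota$. Its complement consists of collars and of cusps $|\zeta_j|<\iota'$, with $\iota'$ absolute. We have $\rho(x)\le C\sup_W|x|$. For critical points in the collars this is the maximum principle. In a cusp write $x=a_j/\zeta_j+h$, use Cauchy's estimates, and recall that $x=h+\zeta_jh'$ at a critical point.

Cover $W$ by at most $Cg$ discs $B_i$ of radius $\iota/4$, with centres $o_i\in W$, such that the doubled discs have bounded overlap. Let $D_i$ be the Dirichlet integral of $x$ over the doubled disc. Subtracting from $x$ its polar parts, cut off inside the cusps, leaves a smooth function on $X$. Its $\partial$ and $\bar\partial$ derivatives have the same $L^2$ norm. It follows that $\sum D_i\le C\sum|a_j|^2$.

Assume $\|x\|^2\le2r$, which has probability at least $1/2$. Then $\sum D_i\le Cg$, and $x$ is $C\sqrt{D_i}$-Lipschitz on $B_i$. Join two centres if their discs meet each other, or meet the boundary of the same collar. This graph is connected and has bounded valence. The means of $x$ over the two boundary circles of a collar agree. So the increments of $x$ along all edges have total modulus at most $C\sum\sqrt{D_i}\le Cg$.

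We record three things: the integers $\lceil D_i\rceil$, the Gaussian integers nearest to the $x(o_i)$, and an approximation within $1$ of each function $x-x(o_i)$ on $B_i$. There are at most $C^g$ possibilities for the first, and likewise for the second, by following a spanning tree. Using grids of mesh $c/\sqrt{1+\lceil D_i\rceil}$, there are at most $\exp(C\sum(1+D_i))\le C^g$ for the third. Functions with the same record differ by at most $4$ on $W$. So some translate of the symmetric convex set $\{\sup_W|x|\le4\}$ has measure at least $C^{-g}$. By Anderson's inequality the set itself does too.
\end{proof}

The second estimate uses Zakharyuta's factorization of a determinant into directional Chebyshev constants \cite{za}.

\begin{lemma}\label{det}
Let $\cK\subset\C^r$ be compact, of standard Gaussian measure at least $B^{-r}$. For homogeneous polynomials $F_1,\dots,F_R$ of degree $k$, the determinant of their coefficients has modulus at most
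$$
R^{R/2}(\sqrt\pi B)^{kR}\prod_i\sup_{\cK}|F_i| .
$$
\end{lemma}

\begin{proof}
By John's theorem there is a hermitian norm between $\sup_\cK$ and $\sqrt R\sup_\cK$. Orthogonalize the monomials in increasing lexicographic order. This gives polynomials $P_\alpha$ with leading term $y^\alpha$. By Hadamard's inequality the determinant is at most $\prod\|F_i\|/\prod\|P_\alpha\|$.

The product $P=\prod P_\alpha$ has leading term $(y_1\cdots y_r)^M$, where $M=kR/r$. For a monic polynomial $H$ of degree $M$ in one variable, H\"older's inequality bounds the Gaussian mean of $|H|^{-1/M}$ by the largest mean of a function $|y-a|^{-1}$, which is $\sqrt\pi$. Integrating over $y_1,y_2,\dots$ in turn, we see that $|P|^{-1/M}$ has mean at most $\pi^{r/2}$. Therefore
$\prod\|P_\alpha\|\ge\sup_\cK|P|\ge(\sqrt\pi B)^{-rM}$.
\end{proof}

\begin{theorem}\label{thm3}
For large $g$ there are integers $M>0$ and $0\le M_j\le M$, and a nonzero section $f$ of $\lambda^{-M}\otimes\bigotimes_j\psi_j^{M_j}$ on $\mb_{g,3g}$ over $\Z$, such that
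$$
\sup\|f\|\le\exp(-cMg\log g).
$$
\end{theorem}

\begin{proof}
Take $k$ large and $M=kR/r$. By Lemma~\ref{half}, the generic fibre of $\Sym^k\cV^*$ has a basis consisting of at least $R/2$ small elements and a set $S$ of monomials $a^\alpha$. Let $f$ be their exterior product. With $\mathbb E$ the Hodge bundle, there is an exact sequence
$$
0\to{\mathbb E}\to\bigoplus_{j=1}^d\psi_j\to\cV^*\to\cO\to0 .
$$
It identifies $\det\Sym^k\cV^*=(\det\cV^*)^M$ with $\lambda^{-M}\otimes\bigotimes\psi_j^M$. The monomial $a^\alpha$ takes values in $\psi^{-\alpha}$, and the sum of $\alpha_j$ over all monomials is $M$. So $f$ is an integral section on ${\mathcal M}_{g,d}$ of a bundle of the stated type.

At a complex point, the small elements are bounded on $\cK$ by $C^ke^{-tk/3}$, and $a^\alpha$ is bounded by $C^kb^{\alpha_0}$. The map ${\mathbb E}\to\bigoplus\psi_j$ has norm at most $C$, since the cusp discs are disjoint. Hence our metric on $\lambda^{-1}\otimes\bigotimes\psi_j$ is at most $C^g$ times the metric which the norm of Lemma~\ref{ball} induces on $\det\cV^*$. Lemmas~\ref{ball} and~\ref{det} give
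$$
\log\|f\|\le-\tfrac16tkR+CkR+M\log b+CgM+\tfrac12R\log R .
$$
Since $kR=rM$ and $t=\frac13\varepsilon^2\log d$, this is at most $-cMg\log g$.

Near the boundary, local generators of $\psi_j$ have norm bounded below, by (\ref{schwarz}). Those of $\lambda$ have norm of logarithmic growth. So the bounded section $f$ has no poles there. The boundary divisors are flat over $\Z$, and thus $f$ extends to $\mb_{g,d}$ over $\Z$.
\end{proof}

{\it Proof of Theorem~\ref{thm2}.}
Let $f$ be as in Theorem~\ref{thm3}. For $X$ outside a proper closed subset of the moduli space, $f$ does not vanish identically on the configurations of $d$ points of $X$. It then defines a rational section of $\lambda^{-M}\otimes\bigotimes\omega_j^{M_j}$ on the fibre power $\mathcal X^d$ over $\cO_K$. This section is regular where the points are distinct and smooth. Along a diagonal $\Delta_{ij}$ we generically have $\psi_i=\omega_i(\Delta_{ij})$ and $\psi_j=\omega_j(\Delta_{ij})$. So the cycle
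$$
Z=\operatorname{div}f+2M\sum_{i<j}\Delta_{ij}
$$
is effective.

At an infinite place let $\iota_j$ be the least of $1$, the injectivity radius of $X$ at $p_j$, and the distances from $p_j$ to the other points. By (\ref{schwarz}), $\|d\zeta_j\|_{\rm hyp}\le C/\iota_j$. Choose the points independently according to hyperbolic area. There are at most $3g-3$ collars and $3g$ points, and the area is $4\pi(g-1)$. So $\iota_j<s$ has probability at most $Cs$. Therefore the mean of $\log\|f\|_{\rm hyp}$ is at most $M(Cg-cg\log g)$.

Let $\bar\omega'$ be the nef bundle of Lemma~\ref{comp}, and put $a=\bar\omega'^2/[K:\Q]$. Then $0\le a\le h_{WP}(X)+Cg$, and $\bar\omega\cdot\bar\omega'\le\bar\omega'^2$. Intersect $Z$ with $\bar\omega_1'\cdots\bar\omega_d'$ and divide by $M[K:\Q](2g-2)^d$. By (d) we get
$$
0\le\frac{d}{2g-2}\,a+\frac{d(d-1)}{(2g-2)^2}\,a-h_F(X)+Cg-cg\log g .
$$
The coefficients of $a$ are bounded, and $h_F(X)\ge-Cg$. Hence $h_{WP}(X)\ge cg\log g$ for large $g$.
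\qed

\medskip
{\it Remark:}\/ Sections of $k\kappa_1$ are forms of weight $12k$. By Theorem~\ref{thm1} and a packing argument, the logarithm of the number of integral ones with $\sup\|f\|\le1$ is at most
$$
(6\log g!+o(1))\frac{V_g}{(3g-3)!}\,k^{3g-2}.
$$
This is an arithmetic companion of the upper bound in (\ref{vol}). We have not proved a matching lower bound for this count. Nor do we know whether $\ess_F(g)/(g\log g)$ converges.

\medskip
Finally, Lemma~\ref{comp} and Theorems~\ref{thm1} and~\ref{thm2} give
$$
cg\log g\le\ess_{WP}(g)\le12\ess_F(g)+Cg\le6\log g!+Cg,
$$
which proves (\ref{order}). Together with Lemma~\ref{dual} we obtain the following.

\begin{corollary}
There is a constant $c>0$ such that the following hold for all large $g$.
\begin{itemize}
\item[(i)] The curves over $\overline\Q$ with $h_F\le\frac12g\log g$ are Zariski dense in ${\mathcal M}_g$. Those with $h_F\le cg\log g$ lie in a proper closed subset.
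\item[(ii)] Some nonzero form, of some weight $k$, has $\sup\|f\|\le g^{-cgk}$. No nonzero form of weight $k$ has $\sup\|f\|\le g^{-gk/2}$.
\end{itemize}
\end{corollary}

\end{document}
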